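\documentclass{amsart}
\usepackage{amsmath,amssymb}
\let\mod=\undefined
\DeclareMathOperator{\mod}{mod}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ri}{\rad^{\infty}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Stable tubes of tame algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Auslander-Reiten quiver of a tame algebra has only finitely many stable tubes of rank greater than six. In particular, the periods of its periodic modules are bounded. We also show that every stable tube belongs to a unique generic module, and that the ranks $p$ of the tubes belonging to one generic module satisfy $\sum(1-1/p)\leq 2$, as they do for the separating families of tame quasitilted algebras.
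\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a finite dimensional algebra over an algebraically closed field $k$. We write $\mod A$ for the category of finite dimensional right $A$-modules, $\ri$ for its infinite radical, $D$ for the duality $\Hom_k(-,k)$, and $\Gamma_A$ for the Auslander-Reiten quiver, with translations $\tau=D\Tr$ and $\tau^-=\Tr D$. A stable tube of rank $p$ is a component $\T$ of $\Gamma_A$ of the form $\mathbb{ZA}_\infty/(\tau^p)$. We denote its rank by $p(\T)$ and the direct sum of the modules on its mouth by $H(\T)$. The algebra $A$ is tame if, in each dimension, finitely many one-parameter families contain almost all indecomposable modules. An indecomposable module $G$ is generic if it has infinite dimension but finite length over $\End_A(G)$. By \cite{CB2}, the generic modules of a tame algebra index its one-parameter families of homogeneous tubes. We say that a stable tube $\T$ \emph{belongs to} $G$ if, for every $X$ in $\mod A$, the dimension of $\ri(X,H(\T))$ equals the length of $\Hom_A(X,G)$ over $\End_A(G)$. In this case $\dim_kH(\T)$ is the endolength of $G$.

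We prove the following two theorems on the ranks of stable tubes.

\begin{theorem}\label{thm1}
Let $A$ be a tame algebra. Every stable tube of $\Gamma_A$ belongs to a unique generic module. For every generic module $G$ we have
\[
\sum_{\T\text{ belongs to }G}\Bigl(1-\frac1{p(\T)}\Bigr)\leq 2,
\]
and the inequality is strict if $A$ is domestic.
\end{theorem}

\begin{theorem}\label{thm2}
Let $A$ be a tame algebra. Then all but finitely many stable tubes of $\Gamma_A$ have rank at most $6$. More precisely, the mouth of every stable tube of rank at least $7$ contains a module of dimension at most $(\dim_kA)^3$.
\end{theorem}

Thus, apart from entries equal to $1$, the ranks attached to a generic module form one of the sequences
\[
(p,q),\ (2,2,p),\ (2,3,3),\ (2,3,4),\ (2,3,5);\qquad (2,2,2,2),\ (3,3,3),\ (2,4,4),\ (2,3,6).
\]
All of these occur for canonical algebras. The number $6$ in Theorem \ref{thm2} is optimal, because a tubular algebra of type $(2,3,6)$ has infinitely many stable tubes of rank $6$ (see \cite{Ri}).

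\begin{corollary}\label{cor}
Let $A$ be a tame algebra. There is an integer $m\geq1$ such that $\tau^mX\cong X$ for every $\tau$-periodic indecomposable module $X$. If $A$ is domestic and has $\mu$ generic modules, then $\Gamma_A$ has at most $3\mu$ stable tubes of rank greater than $1$.
\end{corollary}

The list above comes from the classification of modules over tame hereditary and tubular algebras \cite{DR}, \cite{Ri}. By \cite{LP} and \cite{LS}, it divides the algebras with a separating tubular family into Euclidean, tubular and wild types. This division is the main tool in the characterization of tilted algebras through short chains by Jaworska, Malicki and Skowro\'nski \cite{JMS}, which was our starting point. A tube of an arbitrary tame algebra need not be separating or generalized standard, and its modules may lie on short cycles in $\ri$. Theorem \ref{thm1} shows that the same list applies nevertheless.

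The closest general result is Crawley-Boevey's theorem \cite{CB1} that, in each dimension, almost all indecomposable modules over a tame algebra lie in tubes of rank $1$. For its converse see the recent preprint \cite{CCWX} and the references there. That theorem gives no bound on the ranks of the remaining tubes, of which there may be infinitely many. Bounds are known for generalized standard tubes \cite{S1}, and for classes whose components have been described, such as string algebras \cite{BR}, tame blocks \cite{E} and cycle-finite algebras \cite{S2}. The construction of generic modules from tubes is due to Krause \cite{K2}. We are not aware of an earlier proof of either assertion of Corollary \ref{cor}. Tubular algebras realize each of the ranks $1,2,3,4,6$ infinitely often. We do not decide whether a tame algebra can have infinitely many tubes of rank $5$.

The main step is to construct large modules which behave towards a given tube like line bundles on a weighted projective line \cite{GL}, once the maps factoring through a fixed module are ignored. Kernels of maps from these modules to tubes encode subspace problems. Star quivers then give Theorem \ref{thm1}. For a tube of rank at least $7$ we obtain either Nazarova's wild poset $(N,5)$ \cite{N}, or an irreducible monomorphism whose cokernel lies on the mouth. The second possibility forces a small module onto the mouth.

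For unexplained notions we refer to \cite{ASS}, \cite{ARS} and \cite{Ri}.

\section{Preliminaries}

Modules denoted by $X$, $W$ or $Z$ are finite dimensional. For maps $y$ and $g$ with the same codomain, we write $y\preceq g$ if $y$ factors through $g$. Let $0\to V\to U\xrightarrow{g}T\to0$ be exact in $\mod A$. The Auslander-Reiten formulas give the following facts (see \cite[IV.4]{ARS}).
\begin{itemize}
\item[(A1)] Every map $V\to X$ extends to $U$ if and only if every map $\tau^-X\to T$ lifts to $U$.
\item[(A2)] If $y\colon X\to T$ and $y\not\preceq g$, then $yv\not\preceq g$ for some $v\colon\tau^-V\to X$.
\end{itemize}
Let $f\colon X\to X'$ be the direct sum of the minimal left almost split maps starting at the indecomposable summands of $X$. Since Hom-spaces have finite dimension, we also have
\begin{itemize}
\item[(A3)] $\ri(X,-)=\ri(X',-)f$, and dually.
\end{itemize}

From now on $A$ is tame. The following theorem is due to Crawley-Boevey \cite[Theorem D]{CB1}, \cite[Section 5]{CB2}.

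\begin{theorem}\label{CB}
For each generic module $G$ there are an algebra $R=k[x,f^{-1}]$ and an $R$-$A$-bimodule $B$, free over $R$ of rank the endolength of $G$, such that $G\cong k(x)\otimes_RB$ and the following statements hold.
\begin{enumerate}
\renewcommand{\labelenumi}{\rm(\roman{enumi})}
\item The functor $-\otimes_RB$ preserves indecomposability and almost split sequences and reflects isomorphism classes. Thus the modules $N_\lambda[j]=B/(x-\lambda)^jB$, for $\lambda\in k$ with $f(\lambda)\neq0$, form stable tubes of rank $1$.
\item For each $d$ there are only finitely many generic modules of endolength at most $d$, and almost all indecomposable modules of dimension $d$ have the form $N_\lambda[j]$ for one of them.
\item $A$ is domestic if and only if it has finitely many generic modules.
\end{enumerate}
\end{theorem}

By (ii), the modules of dimension $d$ are covered by finitely many families with at most $d$ parameters each. This gives the usual estimate (compare \cite{P}).
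\begin{itemize}
\item[(P)] If a variety $\mathcal V$ parametrizes a family of $d$-dimensional modules, and each isomorphism class occurs on a subset of dimension at most $e$, then $\dim\mathcal V\leq e+d$.
\end{itemize}

Let $\Lambda$ be the Kronecker algebra. For a $k[x]$-module $V$, let $\widetilde V$ be the $\Lambda$-module $V\rightrightarrows V$ with maps $1$ and $x$. Put $C=\widetilde{k(x)}$. The indecomposable preprojective $\Lambda$-modules are its submodules $P_n=(k[x]_{<n}\rightrightarrows k[x]_{\leq n})$, $n\geq0$.

\begin{lemma}\label{kron}
Let $G$ be a generic module. There is a finite dimensional $\Lambda$-$A$-bimodule whose tensor functor $\Psi\colon\Mod\Lambda\to\Mod A$ has a right adjoint $\Phi$ satisfying
\[
\Phi G\cong C\oplus(k(x)\otimes_kQ)
\]
as $k(x)\otimes_k\Lambda$-modules, for some $Q$ in $\mod\Lambda$.
\end{lemma}

\begin{proof}
Let $X$ be a finite dimensional $A$-submodule generating $B$ over $R$. Choose $e\geq1$ such that the kernel of $k[x]\otimes_kX\to B$ is generated in degrees at most $e$. Put $B_1=\sum_{i\leq e}x^iX$ and $B_2=\sum_{i<e}x^iX$. The maps $1,x\colon B_2\to B_1$ define the bimodule, so that
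\[
\Phi=\bigl(\Hom_A(B_1,-)\rightrightarrows\Hom_A(B_2,-)\bigr).
\]
By the choice of $e$, the quotient of $k[x]\otimes_kB_1$ by the relations $x\otimes b=1\otimes xb$, $b\in B_2$, is $k[x]X$. Hence $\Psi\widetilde V\cong V\otimes_RB$ for every $R$-module $V$.

For a module $W$ put $h_j=\dim_k\Hom_A(N_\lambda[j],W)$. By Theorem \ref{CB}(i), the number
\begin{equation}\label{mult}
2h_j-h_{j-1}-h_{j+1}
\end{equation}
is the multiplicity of $N_\lambda[j]$ as a summand of $W$. By adjunction it is also the number of Jordan blocks of size $j$ and eigenvalue $\lambda$ in $\Phi W$. So $\lambda$ is a simple eigenvalue of the regular part of $\Phi N_\lambda[1]$, and every other eigenvalue is $\infty$ or a zero of $f$.

The Kronecker decomposition of $\Phi G$ over $k(x)$ specializes to a decomposition of $\Phi N_\lambda[1]$ for almost all $\lambda$. Therefore $x$ is the only eigenvalue of $\Phi G$ outside $k\cup\{\infty\}$, and it is simple. All the remaining summands are defined over $k$.
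\end{proof}

Put $O=k[[t]]$ and $K=k((t))$, and let $\T$ be a stable tube of rank $p$. Choose irreducible maps in $\T$ satisfying the mesh relations and take inverse limits along the corays (see \cite{K2}). This gives a $K\otimes_kA$-module $L$, finite dimensional over $K$, and a chain of $A$-stable $O$-lattices
\[
\cdots\subset L_{-1}\subset L_0\subset L_1\subset\cdots\subset L,\qquad L_{i-p}=tL_i.
\]
The modules of $\T$ are the $L_i/L_j$, $j<i$, and the natural sequences
\[
0\to L_i/L_j\to L_{i+1}/L_j\oplus L_i/L_{j+1}\to L_{i+1}/L_{j+1}\to0
\]
are almost split. We record three standard consequences.
\begin{itemize}
\item[(T1)] A map $X\to L_i/L_j$ lies in $\ri$ if and only if it lifts to $L_i$. Dually, a map $L_i/L_j\to X$ lies in $\ri$ if and only if it extends to every $L_{i'}/L_j$, $i'>i$.
\item[(T2)] Modulo $\ri$, the maps between two modules of $\T$ are spanned by those induced by powers of $t$.
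\item[(T3)] A map $y\colon X\to L_i/L_{i-1}$ is not in $\ri$ if and only if some projection $\pi\colon L_i/L_j\to L_i/L_{i-1}$ factors through $y$.
\end{itemize}
Here (T1) follows from (A3) by induction on $i-j$, and (T2) follows by factoring through almost split maps. In (T3), if $y\notin\ri$, a lift of $y$ to the longest possible $L_i/L_j$ is a split epimorphism. Conversely, $\pi\in\ri$ would give $\pi=\pi r$ for a radical endomorphism $r$, which is impossible.

\begin{lemma}\label{generic}
The tube $\T$ belongs to a unique generic module $G$, and $L\cong K\otimes_{k(x)}G$ for some $k$-embedding $k(x)\to K$.
\end{lemma}

\begin{proof}
The covering of a module variety by the finitely many families of Theorem \ref{CB}(ii) persists over the algebraic closure $\bar K$. So $\bar K\otimes_KL$ is a direct sum of modules $\bar K\otimes_kX$, with $X$ indecomposable, and of modules
\[
M_a=\bigl(\bar K[x]/(x-\xi_a)^{n_a}\bigr)\otimes_{R_a}B_a,\qquad \xi_a\in\bar K\setminus k,
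\]
where $(R_a,B_a)$ is attached to a generic module.

No summand of the first kind occurs. Indeed, let $f\colon X\to X'$ be minimal left almost split. By (A3) and (T1),
\[
\Hom_A(X,L_i)=\Hom_A(X',L_i)f+\Hom_A(X,L_{i-1})
\]
for all $i$. Nakayama's lemma gives $\Hom_A(X,L_0)=\Hom_A(X',L_0)f$. Hence no map $\bar K\otimes X\to\bar K\otimes L$ is a split monomorphism.

We show that $m=\sum n_a$ equals $1$. Put $S=k[[t,t']]$. Let $L'$ and $L''$ be obtained from $L_0$ by extending scalars along $t\mapsto t$ and $t\mapsto t'$, and consider the finitely generated $S$-module
\[
\mathcal H=L'\otimes_{S\otimes A}\Hom_S(L'',S).
\]
Its fibre at a prime is dual to the space of maps between the fibres of $L'$ and $L''$. Let $\gamma_{ab}$ be the generic, hence minimal, dimension of the space of maps between modules of the forms $M_a$ and $M_b$ as their two eigenvalues vary. The fields $k((t))$ and $k((t'))$ are linearly disjoint over $k$, so $\mathcal H$ has rank $\sum\gamma_{ab}$.

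The number \eqref{mult} is also the multiplicity of $R/(x-\lambda)^j$ in $B\otimes_ADW$. Hence
\[
\dim\End_A(N_\lambda[n])=n+\dim\Hom_A(N_\mu[n],N_\lambda[n])\qquad(\mu\neq\lambda),
\]
and so $\dim_{\bar K}\End(M_a)\geq n_a+\gamma_{aa}$. Thus the fibre of $\mathcal H$ at the prime $(t-t')$ has dimension at least $m+\sum\gamma_{ab}$. Since $S[t^{-1}]$ is a principal ideal domain, there are $S$-linear maps
\[
\mathcal H'\to\mathcal H\to\mathcal H',\qquad \mathcal H'=\bigoplus_{i=1}^mS/(t-t')^{e_i},\quad e_i\geq1,
\]
whose composite is multiplication by some $t^c$.

Take $j>c$ and put $X=L_0/t^jL_0$. As an $O$-module, $\mathcal H/t'^j\mathcal H$ is $L_0\otimes_ADX$. Its number of cyclic torsion summands is the dimension of $\Hom_A(L_0/tL_0,X)$ modulo the maps which extend along the whole ray. By (T1) and (T2) this number is at most $1$. Therefore $t^c(\mathcal H'/t'^j\mathcal H')$ is a cyclic $O$-module. It is a direct sum of $m$ nonzero modules, so $m=1$.

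Thus $\bar K\otimes_KL\cong\bar K\otimes_{k(x)}G$ for a generic module $G$, with $x$ acting as some $\xi\notin k$. By Lemma \ref{kron}, $\xi$ is the only eigenvalue of $\Phi L$ outside $k\cup\{\infty\}$, and it is simple. Hence $\xi\in K$, and the isomorphism descends to $K$ by the Noether-Deuring theorem. Finally, (T1) gives
\[
\dim_k\ri(X,H(\T))=\dim_K\Hom_A(X,L)=\dim_{k(x)}\Hom_A(X,G)
\]
for every $X$. The last number is the length over $\End_A(G)$, and these lengths determine $G$ by \cite{CB3}.
\end{proof}

For the rest of this section, fix a generic module $G$ and finitely many stable tubes $\T_1,\dots,\T_s$ belonging to it. A module is \emph{external} if it has no indecomposable summand in these tubes. Let $\T$ be one of the tubes, $H=H(\T)$, and $E$ a module on its mouth.

A map $X\to H$ is \emph{$W$-negligible} if it is a sum of composites $X\to W\to H$ whose second factors lie in $\ri$. For external $W$ this just means that it factors through $\add W$. A sequence of maps $y_n\colon X_n\to E$ is \emph{deep} if, for every $W$, only finitely many $y_n$ are $W$-negligible. A deep sequence $g_n\colon Z_n\to E$ is a \emph{rank one sequence at $E$} if there is a module $W$ such that, for all large $n$, the module $Z_n$ is indecomposable and external and
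\begin{equation}\label{rankone}
\Hom_A(Z_n,H)=kg_n+\{W\text{-negligible maps}\}.
\end{equation}
The translations $\tau$ and $\tau^-$ are equivalences of stable categories, and maps to $H$ through projective or injective modules are $(A\oplus DA)$-negligible. Hence both translations preserve deep sequences and rank one sequences.

\begin{lemma}\label{exist}
There are modules $Z_n$ with $\dim_kZ_n\to\infty$ such that, for each $i$, there is a rank one sequence $Z_n\to E^i$ at some module $E^i$ on the mouth of $\T_i$.
\end{lemma}

\begin{proof}
Put $Y_n=\Psi P_n$. Let $F$ be an extension field of $k(x)$. A map $y\colon Y_n\to F\otimes G$ gives, by adjunction and Lemma \ref{kron}, a map $P_n\to F\otimes C$. This is multiplication by an element $\sigma(y)\in F$, which we call the symbol of $y$. The symbol is $F$-linear and not identically zero. Choose an indecomposable summand $Z_n$ of $Y_n$ admitting a map to $G$ with nonzero symbol. Here maps from $Z_n$ are extended by zero on a fixed complement.

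Finite dimensional regular and preinjective $\Lambda$-modules have no nonzero maps to $F\otimes C$. For fixed $W$ and large $n$, there are no nonzero maps from $P_n$ to the preprojective part of $\Phi W$. Consequently,
\begin{equation}\label{zero}
\text{for large $n$, every map $Y_n\to F\otimes G$ through $\add W$ has symbol zero.}
\end{equation}
Now let $\T$ be one of the tubes, and identify its module $L$ with $K\otimes G$.

\textbf{Step 1.} We show that $Z_n\notin\T$ for large $n$. Fix $m$ such that $P_m$ has no nonzero map to the preprojective part of $Q$. For $g\colon X\to L$, let $\rho(g)$ be the rank of the $k$-linear map
\[
\Hom_A(Y_m,X)\to K,\qquad u\mapsto\sigma(gu).
\]
Polynomials of degree at most $n-m$ give maps $P_m\to P_n$. So $\rho(g)\geq n-m+1$ when $g\colon Z_n\to L$ has nonzero symbol. In particular, $\dim_kZ_n\to\infty$.

It suffices to bound $\rho(g)$ for $X=L_i/L_j$ with $0\leq i<p$. By (T1) and (T2), the maps $Y_m\to X$ which lift to $L_i$ form a subspace of bounded codimension. For some $e$, the lattice $\Phi L_i$ contains $t^eC'\oplus(t^eO\otimes Q)$ with finite codimension, where $C'=(O\rightrightarrows O)$ if $x\in O$, and $C'=(x^{-1}O\rightrightarrows O)$ otherwise. Consider the composite
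\[
\Phi L_i\to\Phi X\xrightarrow{\Phi g}\Phi L\to K\otimes C.
\]
It vanishes on $t^eC'$, since there it factors through a finite dimensional regular module $t^eC'/t^{e'}C'$. By the choice of $m$, it also vanishes on the image of every map $P_m\to t^eO\otimes Q$. This bounds $\rho(g)$ independently of $j$ and $g$.

\textbf{Step 2.} The $\Lambda$-module $\Phi L_i\cap(K\otimes Q)$ is an extension of a finite dimensional module by $t^eO\otimes Q$, which is a direct sum of copies of $Q$. The extension class involves only finitely many copies. So this module is a direct sum of a finite dimensional module $Q_i$ and copies of $Q$. Put $W=\Psi(Q\oplus Q_0\oplus\dots\oplus Q_{p-1})$. By adjunction, every map $Y_n\to L_i$ with symbol zero factors through $\add W$.

The sets $I_i=\sigma(\Hom_A(Z_n,L_i))$ form a chain of fractional ideals of $O$ with $I_{i-p}=tI_i$. Hence $I_i\neq I_{i-1}$ for exactly one class of $i$ modulo $p$, and then $I_i/I_{i-1}\cong k$. Passing to a subsequence and renumbering the lattices, we may assume that this class is $0$ for all $n$.

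Choose $\tilde g_n\colon Z_n\to L_0$ with symbol outside $I_{-1}$, and let $g_n\colon Z_n\to L_0/L_{-1}$ be the induced map. By Step 1, every map $Z_n\to L_i/L_{i-1}$ lifts to $L_i$ when $n$ is large. We can make the symbol of the lift zero by subtracting a map into $L_{i-1}$ and, if $i=0$, a scalar multiple of $\tilde g_n$. This proves \eqref{rankone}.

If $g_n$ is $W'$-negligible, then by (T1) the map $\tilde g_n$ is the sum of a map through $\add W'$ and a map into $L_{-1}$. By \eqref{zero} this is impossible for large $n$. So the sequence is deep. We repeat the argument for each of the finitely many tubes.
\end{proof}

\begin{lemma}\label{deep}
Let $E$ lie on the mouth of one of the tubes, and let $y_n\colon X_n\to E$ be deep. Then every $w\in\ri(X,E)$ satisfies $w\preceq y_n$ for large $n$. Moreover, $w$ factors through an external module.
\end{lemma}

\begin{proof}
We begin with two observations.

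(a) It suffices to find a module $W$ such that every $w$ is, for large $n$, the sum of a $W$-negligible map and a map $\preceq y_n$. Indeed, take $f\colon W\to W'$ as in (A3), and apply this property to a basis of $\ri(W',E)$. For large $n$, the $\End_A(W)$-module $\ri(W,E)$, modulo the maps $\preceq y_n$, then equals its own radical and so vanishes. Hence all $W$-negligible maps are $\preceq y_n$.

(b) Let $\theta$ be a linear form on $\Hom_A(X,E)$ which is nonzero on $\ri(X,E)$. Then there is a module $W$ such that every $y\colon X'\to E$ with $\theta(y\Hom_A(X,X'))=0$ is $W$-negligible. Indeed, these maps form the kernel of a morphism $\Hom_A(-,E)\to D\Hom_A(X,-)$ of finitely presented functors. So they are exactly the maps $\preceq y_0$ for a single $y_0\colon W\to E$. If $y_0\notin\ri$, then by (T3) and (T1) all of $\ri(X,E)$ factors through $y_0$, contrary to the choice of $\theta$.

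Suppose first that $E$ carries the rank one sequence $g_m$ of Lemma \ref{exist}, with $W$ as in \eqref{rankone}. Discarding finitely many terms, we may assume that no $g_m$ is $W$-negligible. By (b), the subspaces $g_m\Hom_A(X,Z_m)$ span $\ri(X,E)$. For fixed $m$, apply (b) to the form on $\Hom_A(Z_m,E)$ whose kernel consists of the $W$-negligible maps. It shows that, for large $n$, the map $g_m$ factors through $y_n$ up to a $W$-negligible map. Now (a) proves the first claim for $E$.

If the claim holds for $\tau E$, then $\tau w\preceq\tau y_n$ for large $n$. So $w$ factors through $y_n$ up to an $A$-negligible map, and (a) applies again. This covers the whole mouth. The last assertion follows by taking for $y_n$ a suitable translate of $g_n$.
\end{proof}

By the last assertion, we may always take $W$ external when speaking of negligible maps. We also note the following consequence. Let $g_n\colon Z_n\to E$ be a rank one sequence and let $W$ be fixed. For large $n$, and all $y\colon X\to E$ and $a\colon Z_n\to X$,
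\begin{equation}\label{dom}
\text{if $ya-cg_n$ is $W$-negligible for some $0\neq c\in k$, then $g_n\preceq y$.}
\end{equation}
Indeed, $ya-cg_n=g_nr$ by Lemma \ref{deep}. The endomorphism $r$ is not invertible, because $g_n$ is not $W$-negligible. So $c+r$ is invertible.

Write $L^i_j$ for the lattices of $\T_i$. Given a module $E^i$ on its mouth, number them so that $E^i=L^i_0/L^i_{-1}$, and put $E^i[j]=L^i_0/L^i_{-j}$.

\begin{lemma}\label{lift}
Let $g^i_n\colon Z_n\to E^i$, $1\leq i\leq s$, be rank one sequences, with chosen lifts $Z_n\to L^i_0$. Fix integers $j_i\geq0$, and let $\pi_n\colon Z_n\to T=\bigoplus_iE^i[j_i]$ be the induced maps. For every external $X$ and large $n$, each map $X\to T$ factors through $\pi_n$. Moreover, the induced maps $\Ker g^i_n\to\tau E^i$ form a deep sequence.
\end{lemma}

\begin{proof}
We use induction on $\sum j_i$, starting with $T=0$. Assume the claim for $T$. Taking $X=A$ shows that $\pi_n$ is surjective for large $n$. Let $T'$ and $\pi'_n$ be obtained by increasing one $j_i$ by $1$. The kernel $E'$ of $T'\to T$ lies on the mouth of $\T_i$, and $\pi'_n$ restricts to $u_n\colon\Ker\pi_n\to E'$. By Lemma \ref{deep} it suffices to prove that $u_n$ is deep. This also gives the last assertion.

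Suppose that $u_n$ factors through $\add W$, with $W$ external and $n$ large. By induction and (A1), $u_n$ extends to a map $v\colon Z_n\to E'$ through $\add W$. Then $\pi'_n-v=q\pi_n$ for a section $q$ of $T'\to T$. If $j_i\geq1$, no section exists. If $j_i=0$, then $T$ has no summand in $\T_i$, and the equation shows that $g^i_n$ is $(W\oplus T)$-negligible. This fails for large $n$.
\end{proof}

We now define the modules used in both proofs. Assume that $p_i=p(\T_i)\geq2$ for all $i$. For $l$ in a finite set and $1\leq i\leq s$, let $g^{il}_n\colon Z^l_n\to E^i$ be rank one sequences, with chosen lifts to $L^i_0$. Fix a large $n$ and omit it from the notation. Choose finite dimensional spaces
\[
V=\bigoplus_lV_l,\qquad U_i=\bigoplus_{j=1}^{p_i-1}U_{ij},
\]
and a tuple $\alpha$ of surjections $\alpha_i\colon V\to U_i$. Let $X_\alpha$ be the kernel of the composite
\[
\pi_\alpha\colon\ M=\bigoplus_lZ^l\otimes V_l\ \longrightarrow\ \bigoplus_iE^i[p_i-1]\otimes V\ \longrightarrow\ T=\bigoplus_{i,j}E^i[j]\otimes U_{ij}.
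\]
The first map is given by the lifts, and the second by $\alpha$ and the projections.

\begin{lemma}\label{matrix}
The following statements hold for all $n$ beyond a bound independent of the spaces $V_l$ and $U_{ij}$.
\begin{enumerate}
\renewcommand{\labelenumi}{\rm(\roman{enumi})}
\item Each $\pi_\alpha$ is surjective. Every map $X_\alpha\to X_\beta$ extends to some $\varphi\in\End_A(M)$ and so induces some $\psi\in\End_A(T)$. If the map is an isomorphism, then $\varphi$ and $\psi$ are invertible.
\item There are algebra homomorphisms $\varphi\mapsto\varphi_i\in\End_k(V)$ and $\psi\mapsto\psi_i\in\End_k(U_i)$ such that, in {\rm(i)}, $\beta_i\varphi_i=\psi_i\alpha_i$.
\item Each $\psi_i$ preserves the subspaces $\bigoplus_{j'\leq j}U_{ij'}$. The component $V_l\to V_{l'}$ of $\varphi_i$ vanishes unless $g^{il}\preceq g^{il'}$. The components $V_l\to V_l$ are the reductions of $\varphi$ modulo $\rad\End_A(Z^l)$, and so do not depend on $i$.
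\end{enumerate}
\end{lemma}

\begin{proof}
Choose an external $W$, with $A$ as a summand, for which \eqref{rankone} holds for all the sequences $g^{il}$ and $\tau^-g^{il}$. We also require that all maps in $\ri(E^i[j],E^{i'})$, $j<p_i$, factor through $\add W$. By Lemma \ref{lift} and (T1), for large $n$ every map $W\oplus\tau^-W\to T$ factors through $\pi_\alpha$. In particular, $\pi_\alpha$ is surjective.

For $j<p_i$, the module $E^i[j]$ is filtered by $E^i,\tau E^i,\dots,\tau^{j-1}E^i$, and none of these is $\tau^-E^i$. So all maps from $\tau^-Z^l$ to these factors pass through $\add W$. Lifting by (T1) and using induction along the filtration, we see that the same holds for all maps $\tau^-Z^l\to T$. These maps therefore factor through $\pi_\alpha$. By (A1), every map $X_\alpha\to M$ extends to $M$. An endomorphism of $M$ vanishing on $X_\alpha$ factors through $T$, and hence is radical, since $M$ is external. This proves (i).

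Modulo maps through $\add W$, we have $\Hom_A(Z^l,E^i)=kg^{il}\neq0$. So each $a\colon Z^l\to Z^{l'}$ determines a scalar $c$ by $g^{il'}a\equiv cg^{il}$. These scalars define $\varphi_i$, and the stated vanishing follows from \eqref{dom}. By (T2), the composite of a map $E^i[j]\to E^i[j']$ with the projection to $E^i$ is, modulo $\ri$, a scalar multiple of the projection. The scalar is zero if $j<j'$. These scalars define $\psi_i$. Now compose $\pi_\beta\varphi=\psi\pi_\alpha$ with $T\to E^i\otimes U_i$ and reduce modulo maps through $\add W$. This gives $\beta_i\varphi_i=\psi_i\alpha_i$.
\end{proof}

For fixed $n$, the modules $X_\alpha$ form a vector bundle over the variety of tuples $\alpha$. We may therefore apply (P) on a dense open subset of this variety.

\section{Proof of Theorem \ref{thm1}}

The first assertion is Lemma \ref{generic}. Let $\T_1,\dots,\T_s$ be distinct tubes of ranks $p_i\geq2$ belonging to $G$, and put $\delta=\sum_i(1-1/p_i)$. We apply Lemma \ref{matrix} to the single sequence of modules $Z_n$ from Lemma \ref{exist}. Let $a$ be a common multiple of the $p_i$, and take $\dim V=a$ and $\dim U_{ij}=a/p_i$.

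The tuples $\alpha$ form a variety of dimension $\delta a^2$. If $X_\alpha\cong X_\beta$, then $\alpha$ and $\beta$ lie in one orbit of the product of $GL(V)$ and the stabilizers of the flags in the $U_i$. This group has dimension $a^2+\delta a^2/2$. Hence (P) gives
\[
(\delta/2-1)a^2\leq\dim_kX_\alpha\leq a\dim_kZ_n.
\]
Keeping $n$ fixed and letting $a$ grow, we obtain $\delta\leq2$.

Suppose now that $\delta=2$ and that $A$ is domestic. Let $a$ be the least common multiple of the $p_i$. The subspaces $\alpha_i^{-1}(\bigoplus_{j'\leq j}U_{ij'})$ of $V$, for $0\leq j\leq p_i-2$, form a representation of a Euclidean star quiver. Its dimension vector is the minimal imaginary root, and every representation of this dimension with injective structure maps arises in this way. By \cite{DR}, we may choose infinitely many $\alpha$ giving pairwise nonisomorphic indecomposable representations.

The corresponding modules $X_\alpha$ are pairwise nonisomorphic by Lemma \ref{matrix}. They are also indecomposable. Indeed, if $\varphi$ extends an idempotent of $\End_A(X_\alpha)$, then $\varphi^2-\varphi$ is radical. So $\varphi_1$ is an idempotent preserving all the subspaces, and it equals $0$ or $1$. Hence $\varphi$ or $1-\varphi$ is nilpotent.

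Let $W$ be as in the proof of Lemma \ref{matrix}, and let $F(X)$ be the quotient of $\Hom_A(X,H(\T_1))$ by the maps through $\add W$. We claim that
\begin{equation}\label{bound}
1\leq\dim_kF(X_\alpha)\leq c,\qquad\text{where } c=a+\dim_k\Ext^1_A(T,H(\T_1)).
\end{equation}
The upper bound follows from $\dim_kF(M)=a$ and the sequence $0\to X_\alpha\to M\to T\to0$. For the lower bound, let $T'\to T$ be the nonsplit epimorphism obtained by lengthening one summand $E^1[j]$ by one step. Lift $\pi_\alpha$ to $T'$ and restrict the lift to $X_\alpha$. This gives a map to a mouth module of $\T_1$. If it factored through $\add W$, it would extend to $M$ by (A1), and $T'\to T$ would split.

The functor $F$ is finitely presented, so $\dim_kF$ is additive on all but finitely many almost split sequences. For fixed $n$, the modules $X_\alpha$ have the same dimension. By Theorem \ref{CB}(ii), one of them therefore has the form $N_\lambda[j]$, for some generic module, with
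\[
\dim_kF(N_\lambda[j])=j\dim_kF(N_\lambda[1]).
\]
Then $j\leq c$ by \eqref{bound}. Let $d$ be the largest endolength of a generic $A$-module, which exists by Theorem \ref{CB}(iii). We obtain
\[
a\dim_kZ_n-\dim_kT=\dim_kX_\alpha\leq cd
\]
for all large $n$. This contradicts $\dim_kZ_n\to\infty$. \qed

\section{Proof of Theorem \ref{thm2}}

Fix a stable tube $\T$ and put $H=H(\T)$. We use Section 2 for this tube alone. Let $E$ lie on its mouth. We call an epimorphism $g\colon U\to E$ a \emph{waist} if $g\in\ri$ and every $y\colon X\to E$ satisfies $y\preceq g$ or $g\preceq y$. The last condition says that $\Ker g\to U$ is irreducible \cite[V.5]{ARS}. Kernels and cokernels of irreducible maps were studied in \cite{K1}, and their behaviour under syzygies over selfinjective algebras in \cite{GZ}. The next lemma does not use tameness.

\begin{lemma}\label{waist}
If there is a waist $g\colon U\to E$, then some module on the mouth of $\T$ has dimension at most $(\dim_kA)^3$.
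\end{lemma}

\begin{proof}
Put $d=\dim_kA$, and suppose that all mouth modules have dimension greater than $d^3$. Let $V=\Ker g$, and let $\eta\in\Ext^1_A(E,V)$ be the class of $g$. Every nonsurjective map to $E$ factors through $g$. Below, $S$ and $S'$ are simple modules. Note that $\sum_{S'}\dim_k\Ext^1_A(S',S)\leq d$.

\textbf{Step 1.} We show that $\varphi\eta=0$ for every $\varphi\colon V\to S$. Otherwise choose a linear form $\lambda$ on $\Ext^1_A(E,S)$ with $\lambda(\varphi\eta)\neq0$. Let $q\colon E\to S'$ be nonzero. Since $\eta$ vanishes on $\Ker q$, we have $\eta=\theta q$ with $\theta\in\Ext^1_A(S',V)$, and so $\varphi\eta=(\varphi\theta)q$. Thus $q\mapsto\lambda(-\cdot q)$ embeds $\Hom_A(E,S')$ in $D\Ext^1_A(S',S)$. Hence the top of $E$ has length at most $d$, and $\dim_kE\leq d^2$, a contradiction.

\textbf{Step 2.} We show that $\varepsilon\eta=0$ for every $\varepsilon\in\Ext^1_A(V,S)$. Otherwise choose a linear form $\lambda$ on $\Ext^2_A(E,S)$ with $\lambda(\varepsilon\eta)\neq0$. Let $\xi\in\Ext^1_A(E,S')$ be nonzero, represented by $y\colon X\to E$. If $g\preceq y$, then $\xi=\varphi\eta$ for some $\varphi\colon V\to S'$, contrary to Step 1. So $y\preceq g$, and $\eta=b\xi$ for some $b\colon S'\to V$. Then $\varepsilon\eta=(\varepsilon b)\xi$, and as before $\Ext^1_A(E,S')$ embeds in $D\Ext^1_A(S',S)$. Hence the projective cover of the first syzygy of $E$ has at most $d$ indecomposable summands. This gives $\dim_k\tau E\leq d^2$, a contradiction.

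\textbf{Step 3.} We show that $\tau g$ is a waist. Let $P$ be indecomposable projective. Since $\sum_S\dim_k\Ext^1_A(S,P)\leq d^2$, we have $\dim_k\tau^-P\leq d^3$. So all maps $\tau^-P\to E$ are nonsurjective and factor through $g$. By (A1), the map $\Hom_A(U,A)\to\Hom_A(V,A)$ is onto.

By Steps 1 and 2, the horseshoe lemma applied to minimal projective presentations of $V$ and $E$ gives a minimal presentation of $U$. The Nakayama functor and the snake lemma now yield an exact sequence
\[
0\to\tau V\to\tau U\xrightarrow{\tau g}\tau E\to0.
\]
Applying $\Hom_A(DA,-)$ returns the exact sequence of the kernels of the three presentations. Hence every map from an injective module to $\tau E$ factors through $\tau g$.

Up to a map through an injective, any map $y$ to $\tau E$ has the form $\tau y'$, extended by zero on injective summands. If $y'\preceq g$, then $y\preceq\tau g$. If $g\preceq y'$, then $\tau g=ya+(\tau g)r$, where $r$ factors through an injective module. As $\tau U$ has no injective summand, $1-r$ is invertible, and $\tau g\preceq y$. Since also $\tau g\in\ri$, it is a waist.

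\textbf{Step 4.} By induction, all the maps $g_i=\tau^ig$, $i\geq0$, are waists. Among all pairs $(i,u)$ with $u\in\ri(X,\tau^iE)$ and $g_i\preceq u$, choose one with $\dim_kX$ minimal. The map $u$ is surjective.

By (A3), we have $u=yf$ with $y\in\ri$ and $f$ radical. Then $y\not\preceq u$, for otherwise $u=ur$ with $r$ nilpotent. By (A2) there is a map
\[
y'\in\ri(\tau^-\Ker u,\tau^iE)
\]
with $y'\not\preceq u$, and so $y'\not\preceq g_i$. Maps through projectives factor through $g_i$, so $\tau y'\not\preceq g_{i+1}$. Therefore $g_{i+1}\preceq\tau y'$. But $\tau y'$ lies in $\ri$, and its domain is a summand of $\Ker u$. This contradicts minimality.
\end{proof}

\begin{lemma}\label{next}
For each rank one sequence $g_n\colon Z_n\to E$ there is a rank one sequence $g'_n$ at $E$ with the following property. For large $n$, every $y\colon X\to E$ satisfies exactly one of the relations $y\preceq g_n$ and $g'_n\preceq y$.
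\end{lemma}

\begin{proof}
Let $V_n=\Ker g_n$, and let $\eta_n\in\Ext^1_A(E,V_n)$ be the class of $g_n$. A lift of $g_n$ to $L_0$ induces a map $u_n\in\ri(V_n,\tau E)$, and these maps form a deep sequence by Lemma \ref{lift}. The class $u_n\eta_n$ is that of the almost split sequence ending at $E$.

By (T2), all radical endomorphisms of $H$ lie in $\ri$. Choose an external $W$ such that they factor through $\add W$ and \eqref{rankone} holds. For large $n$, every map $V_n\to W$ extends to $Z_n$, by Lemma \ref{deep} and (A1). Hence, for any $v\colon V_n\to H$, the class $v\eta_n$ is annihilated by all radical maps $H\to\tau E$. By the Auslander-Reiten formula, the classes in $\Ext^1_A(E,H)$ with this property form a one-dimensional space. So $v-cu_n$ extends to $Z_n$ for some $c\in k$. Since $g_n$ vanishes on $V_n$, we conclude that
\[
\Hom_A(V_n,H)=ku_n+\{W\text{-negligible maps}\}.
\]
Thus exactly one summand $V'_n$ in an indecomposable decomposition of $V_n$ has a map to $H$ which is not $W$-negligible. All maps $V_n\to H$ lie in $\ri$, so $V'_n$ is external by (T3). Hence the restrictions $u_n|_{V'_n}$ form a rank one sequence at $\tau E$. Put $g'_n=\tau^-(u_n|_{V'_n})$.

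Every map $\tau^-V_n\to E$ is a multiple of $g'_n$, extended by zero, plus a $(\tau^-W\oplus A)$-negligible map. For large $n$, these negligible maps are $\preceq g_n$. If $y\not\preceq g_n$, then (A2) gives a map $v$ such that $yv\not\preceq g_n$. The coefficient of $g'_n$ in $yv$ is then nonzero, so $g'_n\preceq y$ by \eqref{dom}. Taking for $y$ the identity of $E$ shows also that $g'_n\not\preceq g_n$. So the two relations exclude each other.
\end{proof}

We now prove Theorem \ref{thm2}. Assume that $p(\T)\geq7$. By Lemma \ref{waist}, it is enough to find a waist. Start with a rank one sequence from Lemma \ref{exist} and apply Lemma \ref{next} three times. For a fixed large $n$, we obtain epimorphisms $g^l\colon Z^l\to E$ in $\ri$, $0\leq l\leq3$. For $l\leq2$ and every map $y$ to $E$,
\begin{equation}\label{alt}
\text{exactly one of $y\preceq g^l$ and $g^{l+1}\preceq y$ holds.}
\end{equation}
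In particular, $g^{l+1}\not\preceq g^l$. We distinguish three cases.

\textbf{Case 1.} We have $g^l\preceq g^{l+1}$ for some $l\leq2$. Then $g^l$ is a waist by \eqref{alt}.

Outside Case 1, applying \eqref{alt} for $l+1$ to $y=g^l$ gives $g^{l+2}\preceq g^l$ for $l=0,1$.

\textbf{Case 2.} We have $g^l\preceq g^{l+2}$ for some $l\leq1$. Put
\[
g=(g^l,g^{l+1})\colon Z^l\oplus Z^{l+1}\to E.
\]
If $y\not\preceq g$, then \eqref{alt} gives $g^{l+1}\preceq y$ and $g^l\preceq g^{l+2}\preceq y$. So $g\preceq y$, and $g$ is a waist.

\textbf{Case 3.} Neither of the preceding cases holds. Then $g^0\not\preceq g^3$, because $g^3\preceq g^1$. So the only possible relations between distinct $g^l$ are
\[
g^2\preceq g^0,\qquad g^3\preceq g^0,\qquad g^3\preceq g^1.
\]
These define the poset $N$. The modules $E[1],\dots,E[6]$ will supply a flag of five proper subspaces. Since $p(\T)\geq7$, we may apply Lemma \ref{matrix} with
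\[
(\dim V_0,\dots,\dim V_3)=(7m,14m,14m,7m),\qquad \dim U_{1j}=6m\quad(1\leq j\leq6),
\]
and $U_{1j}=0$ for $j>6$. The maps $\alpha$ form a variety of dimension $42\cdot36\,m^2=1512m^2$. The invertible maps $\varphi_1$ and $\psi_1$ lie in groups of dimensions
\[
49(1+4+4+1+2+1+2)m^2=735m^2\qquad\text{and}\qquad 21\cdot36\,m^2=756m^2,
\]
respectively. Hence (P) gives
\[
21m^2\leq\dim_kX_\alpha\leq42m\max_l\dim_kZ^l
\]
for every $m\geq1$. This is false for large $m$, so Case 3 does not occur.

We have shown that every stable tube of rank at least $7$ has a mouth module $X$ with $\dim_kX\leq(\dim_kA)^3$. Such a module satisfies $\tau X\not\cong X$. By Theorem \ref{CB}, there are only finitely many of them. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
A tube of rank greater than $1$ contributes at least $1/2$ to the sum in Theorem \ref{thm1}. This gives the second assertion.

By \cite{HPR}, a component of the stable part of $\Gamma_A$ containing a periodic module is finite or of the form $\mathbb{ZA}_\infty/(\tau^p)$. In either case its modules have a common period. If it is a whole component of $\Gamma_A$, then it is a stable tube, since finite components contain projective modules, and Theorem \ref{thm2} bounds its rank. Otherwise it contains a neighbour of a nonstable module $Y$. The $\tau$-orbit of $Y$ is then finite, because $\Gamma_A$ is locally finite, and so it contains a projective module. There are only finitely many such $Y$, hence only finitely many such components. Therefore the periods are bounded.
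\end{proof}

\begin{thebibliography}{99}
\bibitem{ASS} I. Assem, D. Simson, A. Skowro\'nski, \emph{Elements of the Representation Theory of Associative Algebras 1}, Cambridge Univ. Press, 2006.
\bibitem{ARS} M. Auslander, I. Reiten, S. O. Smal\o, \emph{Representation Theory of Artin Algebras}, Cambridge Univ. Press, 1995.
\bibitem{BR} M. C. R. Butler, C. M. Ringel, Auslander-Reiten sequences with few middle terms and applications to string algebras, \emph{Comm. Algebra} 15 (1987), 145--179.
\bibitem{CCWX} L. Chen, Z. Chen, Y. Wen, W. Xia, Auslander-Reiten translation and the representation dimension of tame algebras, arXiv:2611.41684.
\bibitem{CB1} W. Crawley-Boevey, On tame algebras and bocses, \emph{Proc. London Math. Soc.} 56 (1988), 451--483.
\bibitem{CB2} W. Crawley-Boevey, Tame algebras and generic modules, \emph{Proc. London Math. Soc.} 63 (1991), 241--265.
\bibitem{CB3} W. Crawley-Boevey, Modules of finite length over their endomorphism rings, in: \emph{Representations of Algebras and Related Topics}, London Math. Soc. Lecture Note Ser. 168, 1992, 127--184.
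\bibitem{DR} V. Dlab, C. M. Ringel, Indecomposable representations of graphs and algebras, \emph{Mem. Amer. Math. Soc.} 173 (1976).
\bibitem{E} K. Erdmann, \emph{Blocks of Tame Representation Type and Related Algebras}, Lecture Notes in Math. 1428, Springer, 1990.
\bibitem{GL} W. Geigle, H. Lenzing, A class of weighted projective curves arising in representation theory of finite dimensional algebras, in: Lecture Notes in Math. 1273, Springer, 1987, 265--297.
\bibitem{GZ} E. L. Green, D. Zacharia, Auslander-Reiten components containing modules with bounded Betti numbers, \emph{Trans. Amer. Math. Soc.} 361 (2009), 4195--4214.
\bibitem{HPR} D. Happel, U. Preiser, C. M. Ringel, Vinberg's characterization of Dynkin diagrams using subadditive functions with application to $D\Tr$-periodic modules, in: Lecture Notes in Math. 832, Springer, 1980, 280--294.
\bibitem{JMS} A. Jaworska, P. Malicki, A. Skowro\'nski, Tilted algebras and short chains of modules, \emph{Math. Z.} 273 (2013), 19--27.
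\bibitem{K1} H. Krause, The kernel of an irreducible map, \emph{Proc. Amer. Math. Soc.} 121 (1994), 57--66.
\bibitem{K2} H. Krause, Generic modules over artin algebras, \emph{Proc. London Math. Soc.} 76 (1998), 276--306.
\bibitem{LP} H. Lenzing, J. A. de la Pe\~na, Concealed-canonical algebras and separating tubular families, \emph{Proc. London Math. Soc.} 78 (1999), 513--540.
\bibitem{LS} H. Lenzing, A. Skowro\'nski, Quasi-tilted algebras of canonical type, \emph{Colloq. Math.} 71 (1996), 161--181.
\bibitem{N} L. A. Nazarova, Partially ordered sets of infinite type, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 39 (1975), 963--991.
\bibitem{P} J. A. de la Pe\~na, On the dimension of the module-varieties of tame and wild algebras, \emph{Comm. Algebra} 19 (1991), 1795--1807.
\bibitem{Ri} C. M. Ringel, \emph{Tame Algebras and Integral Quadratic Forms}, Lecture Notes in Math. 1099, Springer, 1984.
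\bibitem{S1} A. Skowro\'nski, Generalized standard Auslander-Reiten components, \emph{J. Math. Soc. Japan} 46 (1994), 517--543.
\bibitem{S2} A. Skowro\'nski, Cycle-finite algebras, \emph{J. Pure Appl. Algebra} 103 (1995), 105--116.
\end{thebibliography}

\end{document}
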